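\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ra}{\textnormal{RapDec}(\lambda)}

\begin{document}

\title[Local smoothing without induction on scales]{Square function estimates and local smoothing for Fourier integral operators without induction on scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of two theorems of Gao, Liu, Miao and Xi: the $L^4$ square function estimate and the sharp local smoothing estimates for $2+1$ dimensional Fourier integral operators with cinematic curvature. The proof uses no induction on scales, no constant coefficient estimate and no maximal theorem. Curvature enters through a single non-stationary phase lemma, and the interactions that survive this lemma cancel in an algebraic identity.
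\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Local smoothing conjectures}
Let $(M,g)$ be a compact Riemannian surface without boundary, and let $u$ solve
\begin{equation}\label{wave}
(\partial_t^2-\Delta_g)u=0,\qquad u(\cdot,0)=u_0,\qquad \partial_tu(\cdot,0)=u_1 .
\end{equation}
At a fixed time the solution can lose $s_p=\frac12-\frac1p$ derivatives in $L^p$, $2\le p<\infty$ \cite{SSS}. The local smoothing conjecture, which originates with Sogge \cite{Sogge}, predicts that for $p\ge4$ an average in time wins back almost $1/p$ of them.

The conjecture extends to Fourier integral operators (FIOs). In local coordinates these are finite sums of operators
\begin{equation}\label{FIO}
\mathcal Ff(z)=\frac1{(2\pi)^2}\int_{\R^2}e^{i\phi(z,\xi)}a(z,\xi)\hat f(\xi)\,d\xi,\qquad z=(x,t)\in\R^2\times\R .
\end{equation}
Here $a\in S^\mu$ has compact support in $z$, and $\phi$ is real, smooth for $\xi\neq0$, and homogeneous of degree one in $\xi$. The \emph{cinematic curvature condition} asks for the following at each point $(z,\xi_0)$ of the closed conic support of $a$.
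\begin{itemize}
\item[(H1)] \textbf{Non-degeneracy.} $\det\partial^2_{x\xi}\phi(z,\xi_0)\ne0$.
\item[(H2)] \textbf{Curvature.} If $G\in\R^3$ is a unit vector orthogonal to $\partial_{\xi_1}\nabla_z\phi(z,\xi_0)$ and $\partial_{\xi_2}\nabla_z\phi(z,\xi_0)$, then the Hessian of $\xi\mapsto\langle\nabla_z\phi(z,\xi),G\rangle$ at $\xi_0$ has rank one.
\end{itemize}

\subsection{Main results}
We give a new proof of the following theorem of Gao, Liu, Miao and Xi \cite{GLMX}.

\begin{theorem}[Local smoothing]\label{LS}
If $\mathcal F$ has a symbol of order $\mu$ and satisfies the cinematic curvature condition, then
\[
\|\mathcal Ff\|_{L^p(\R^3)}\le C_{p,\sigma}\|f\|_{L^p_{\mu+s_p-\sigma}(\R^2)},\qquad 4\le p\le\infty,\quad \sigma<\tfrac1p .
\]
\end{theorem}

Modulo smoothing operators, the solution of \eqref{wave} is given by such FIOs, with symbols of order $0$ acting on $u_0$ and of order $-1$ acting on $u_1$ \cite{MSS93,Survey}. As in \cite{GLMX}, this has the following consequence.

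\begin{corollary}[Compact surfaces]
For $p\ge4$ and $\sigma<1/p$,
\[
\|u\|_{L^p(M\times[1,2])}\le C_{p,\sigma}\big(\|u_0\|_{L^p_{s_p-\sigma}(M)}+\|u_1\|_{L^p_{s_p-1-\sigma}(M)}\big).
\]
\end{corollary}

We recall the history briefly. Mockenhaupt, Seeger and Sogge \cite{MSS92,MSS93} reduced local smoothing to a square function estimate and a Nikodym maximal estimate, and proved the latter. For the Euclidean wave equation, Wolff \cite{Wolff} obtained the sharp gain for large $p$. Bourgain and Demeter \cite{BD} reached $p\ge6$, and Beltran, Hickman and Sogge \cite{BHS} carried that range over to FIOs. Guth, Wang and Zhang \cite{GWZ} proved the sharp square function estimate for the cone and so reached $p=4$. The paper \cite{GLMX} transferred their result to variable coefficients.

Variable coefficient results in higher dimensions have since appeared in \cite{GHLW,Wang1}. A proof of the Euclidean conjecture in all dimensions has been announced in \cite{OAI}, by a method that uses the Euclidean structure; see \cite{Wang2}.

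The work closest to ours is that of Cushman, Demeter and Wu \cite{CDW}. They showed that a superorthogonality hypothesis on \emph{ordered} quadruples, weaker than that of \cite{GPRY}, implies an $L^4$ reverse square function estimate with logarithmic loss. They also obtained the estimate of \cite{GWZ} for the fixed light cone with the sharp power of the logarithm.

\subsection{Square function estimates for FIOs}
Let $b\in C_c^\infty(\R^3\times(\R^2\setminus0))$, and suppose that (H1) and (H2) hold on $\supp b$. For $\lambda\ge2$, cover $S^1$ by boundedly overlapping arcs $\theta$ of length $\approx\lambda^{-1/2}$. Let $\{\chi_\theta\}$ be a subordinate partition of unity with $k$-th derivatives $O(\lambda^{k/2})$, extended to be homogeneous of degree zero. Set
\[
T_\theta f(z)=\int e^{i\phi(z,\xi)}b(z,\xi/\lambda)\chi_\theta(\xi)\hat f(\xi)\,d\xi,
\]
and
\[
Tf=\sum_\theta T_\theta f,\qquad Sf=\Big(\sum_\theta|T_\theta f|^2\Big)^{1/2}.
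\]

\begin{theorem}[Square function estimate]\label{SQ}
For all $\eps>0$ and $N\in\mathbb N$,
\[
\|Tf\|_{L^4(\R^3)}\le C_\eps\lambda^\eps\|Sf\|_{L^4(\R^3)}+C_{\eps,N}\lambda^{-N}\|f\|_{L^4(\R^2)} .
\]
\end{theorem}

This is the square function estimate of \cite{GLMX} in different units: the operator $\mathcal F^\lambda$ of that paper satisfies $\mathcal F^\lambda f(\lambda z)=T[f(\lambda\,\cdot)](z)$.

\subsection{Strategy of Proof}
The argument of \cite{GLMX} is an induction on scales for a wave envelope inequality with three parameters. It needs the theorem of \cite{GWZ} for general cones at small scales, a microlocal Kakeya-type estimate, and a variable coefficient Lorentz rescaling. Local smoothing is then deduced from the Nikodym estimate of \cite{MSS93} and the angular square function estimate of C\'ordoba \cite{Cor}.

We work at the single scale $\lambda$ instead. For each $z$, the frequencies $\nabla_z\phi(z,\xi)$ lie on a strictly convex cone. If four points on distinct rays of such a cone satisfy $\zeta_1+\zeta_3=\zeta_2+\zeta_4$, then in a cross-section the chord joining $\zeta_1,\zeta_3$ crosses the chord joining $\zeta_2,\zeta_4$. The cone moves with $z$, but the \emph{order} of its rays does not. So if $F_j=T_{\theta_j}f$ for separated sectors listed in order, the integral of $F_j\overline{F_k}F_l\overline{F_m}$ is negligible unless the indices cross or pair off. Newton's interpolation formula makes this rigorous without freezing the coefficients. The crossing terms then cancel identically in
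\[
\Big|\sum_{j,k}\sgn(j-k)F_j\overline{F_k}\Big|^2 ,
\]
and removing the signs costs a logarithm. This proves Theorem \ref{SQ}. The same non-stationary phase lemma bounds $Sf$ in terms of $f$, which gives Theorem \ref{LS}.

Several ingredients are not new.
\begin{itemize}
\item The principle that ordered superorthogonality controls the $L^4$ norm is due to \cite{CDW}. Lemma \ref{order} is a version with error terms. We prove it in full, but claim no priority for it or for its method.
\item Squares of sums weighted by order signs appear in combinatorics in work of Marcus and Tardos \cite{MT}. Our removal of the signs is the classical estimate for triangular truncation \cite{KP}.
\item Lemma \ref{kernel} is the kernel bound of \cite{SSS}, and the frequency decomposition in Section \ref{S kakeya} is modeled on the Kakeya-type lemmas of \cite{GWZ,GLMX}.
\end{itemize}
Our contribution is to show that one elementary estimate, Lemma \ref{osc}, verifies the ordered hypothesis directly for variable coefficients and also replaces the maximal theorem. The auxiliary wave envelope inequality of \cite{GLMX} is not needed, and we do not reprove it.

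Section \ref{S setup} contains the standard reductions. Section \ref{S outline} derives the $L^4$ estimates from three lemmas, which are proved in Sections \ref{S sign}--\ref{S kakeya} with the help of Section \ref{S geometry}. The Appendix passes to all $p\ge4$.

\subsection{Notation}
We fix $0<\eps<1/2$ and put
\[
\delta=\lambda^{-1/2},\qquad K=\lambda^\eps,\qquad \langle v\rangle=(1+|v|^2)^{1/2}.
\]
We write $\ra$ for a quantity that is $O_{\eps,N}(\lambda^{-N})$ for every $N$. Implicit constants may depend on $\eps$, on $\phi$, on bounds for the derivatives of $b$ and $\chi_\theta$, and on a compact set containing $\supp b$ on which (H1) and (H2) hold. In particular $b$ may vary with $\lambda$.

For bounded $\lambda$ there are boundedly many sectors and the kernels of the $T_\theta$ are Schwartz functions, so our estimates are trivial. We therefore take $\lambda$ large in terms of $\eps$.

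\section{Setup}\label{S setup}

\subsection{Localization}
Let (H1) and (H2) hold at $(z_0,\xi_0)$. By homogeneity and a rotation of $\xi$ and $f$, we may take $\xi_0=(0,1)$. Put $\varphi(z,\alpha)=\phi(z,(\alpha,1))$, so that
\[
\phi(z,\xi)=\xi_2\,\varphi(z,\xi_1/\xi_2)\qquad(\xi_2>0).
\]
We call $\xi_1/\xi_2$ the \emph{slope} of $\xi$. Primes denote derivatives in $\alpha$, and we often suppress $z$. Define
\[
Y_\alpha(z)=\nabla_\xi\phi(z,(\alpha,1))=\big(\varphi'(\alpha),\ \varphi(\alpha)-\alpha\varphi'(\alpha)\big).
\]
Then
\begin{equation}\label{xiY}
\xi\cdot Y_\alpha=\xi_2\varphi(\alpha)+(\xi_1-\alpha\xi_2)\varphi'(\alpha).
\end{equation}

Let $V_0,V_1,V_2$ be the values of $\nabla_z\varphi$, $\nabla_z\varphi'$, $\frac12\nabla_z\varphi''$ at $(z_0,0)$. At $(z_0,\xi_0)$ we have $\partial_{\xi_2}\nabla_z\phi=V_0$ and $\partial_{\xi_1}\nabla_z\phi=V_1$, and these are independent by (H1). The Hessian in (H2) is $\operatorname{diag}(2\langle V_2,G\rangle,0)$. Hence $V_0,V_1,V_2$ form a basis, and for some $\kappa>0$ and all real $c_0,c_1,c_2$,
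\begin{equation}\label{basis}
|c_0V_0+c_1V_1+c_2V_2|\ge\kappa(|c_0|+|c_1|+|c_2|).
\end{equation}

Choose an open ball $\Omega\ni z_0$ and an open interval $J\subset[-\frac12,\frac12]$ containing $0$, so small that on $\Omega\times J$
\begin{equation}\label{close}
|\nabla_z\varphi-V_0|,\ \ |\nabla_z\varphi'-V_1|,\ \ |\tfrac12\nabla_z\varphi''-V_2|\ \le\ \kappa/6 .
\end{equation}
By (H1) we can also arrange that the maps $x\mapsto Y_\alpha(x,t)$ are injective on the slices of $\Omega$, with Jacobians bounded below. Thus
\begin{equation}\label{subm}
\int_\Omega H(Y_\alpha(z))\,dz\lesssim\int_{\R^2}H\qquad(H\ge0,\ \alpha\in J).
\end{equation}

Finitely many such neighborhoods cover the points and directions in $\supp b$. Multiply $b$ by the members of a fine partition of unity in $z$, and sort the sectors into boundedly many groups of small total aperture. Each resulting piece of $T$ either vanishes or lies in one of the neighborhoods, and its square function is at most $Sf$. It therefore suffices to treat one piece.

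From now on, $b$ has $z$-support in a fixed compact subset of $\Omega$. Each $\theta$ is identified with an interval of slopes in $J$, of length $\approx\delta$ and center $\alpha_\theta$. All the frequencies that occur in $T_\theta$ have $\xi_2\approx\lambda$.

\subsection{Divided differences}
For $\alpha,\beta,\gamma\in J$, not necessarily distinct, let
\begin{align*}
\varphi[\alpha,\beta]&=\int_0^1\varphi'(\alpha+r(\beta-\alpha))\,dr,\\
\varphi[\alpha,\beta,\gamma]&=\iint_{r_1,r_2\ge0,\ r_1+r_2\le1}\varphi''(\alpha+r_1(\beta-\alpha)+r_2(\gamma-\alpha))\,dr_1dr_2 .
\end{align*}
These are averages of $\varphi'$ and of $\frac12\varphi''$ over points of $J$, and all their derivatives are bounded. Newton's interpolation formula reads
\begin{equation}\label{newton}
\varphi(\gamma)=\varphi(\alpha)+(\gamma-\alpha)\varphi[\alpha,\beta]+(\gamma-\alpha)(\gamma-\beta)\varphi[\alpha,\beta,\gamma].
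\end{equation}

\subsection{The kernels}\label{S kernels}
For $\alpha\in J$ and $0<s\le1$ set
\[
A_{\alpha,s}\xi=\big(s(\xi_1-\alpha\xi_2),\ s^2\xi_2\big),\qquad
L_{\alpha,s}y=\Big(\frac{y_1}s,\ \frac{y_2+\alpha y_1}{s^2}\Big),
\]
so that $y\cdot\xi=L_{\alpha,s}y\cdot A_{\alpha,s}\xi$ and $\det A_{\alpha,s}=s^3$. The weights
\[
w^N_{\alpha,s}(y)=s^{-3}\langle L_{\alpha,s}y\rangle^{-N}
\]
have integral $O(1)$ for $N\ge3$. A subscript $\theta$ on $Y$, $A$, $L$ or $w$ stands for $\alpha_\theta$.

\begin{lemma}\label{kernel}
For every $N$, the kernel $\mathcal K_\theta$ of $T_\theta$ satisfies
\[
|\mathcal K_\theta(z,y)|\lesssim_N w^N_{\theta,\delta}(Y_\theta(z)-y).
\]
\end{lemma}

\begin{proof}
Let $\alpha=\alpha_\theta$ and $\zeta=A_{\alpha,\delta}\xi$. Then $\xi$ has slope $\gamma=\alpha+\delta\zeta_1/\zeta_2$, and $b(z,\xi/\lambda)\chi_\theta(\xi)$ is a function of $\zeta$ with bounded derivatives, supported where $|\zeta_1|\lesssim1$ and $\zeta_2\approx1$. By \eqref{xiY} and \eqref{newton},
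\[
\phi(z,\xi)-y\cdot\xi=L_{\alpha,\delta}(Y_\alpha(z)-y)\cdot\zeta+\frac{\zeta_1^2}{\zeta_2}\,\varphi[\alpha,\alpha,\gamma].
\]
The last term has bounded derivatives in $\zeta$. Absorb it into the amplitude and integrate by parts.
\end{proof}

If $|y|\ge C_0$ with $C_0$ large, the lemma gives $|\mathcal K_\theta(z,y)|\lesssim_N\delta^{N-3}|y|^{-N}$. By H\"older's inequality, the part of $f$ in this region changes each $T_\theta f$ by $\ra\|f\|_4$ uniformly. In proving $L^4$ estimates we may therefore assume that
\begin{equation}\label{suppf}
\supp f\subset\{|y|\le C_0\},\qquad\text{so that}\quad \|f\|_1\lesssim\|f\|_2\lesssim\|f\|_4 .
\end{equation}

\section{Outline of the Proof}\label{S outline}

The first lemma holds on any measure space.

\begin{lemma}[Ordered superorthogonality]\label{order}
Let $F_1,\dots,F_n\in L^4$ and $E\ge0$. Suppose that $\big|\int F_j\overline{F_k}F_l\overline{F_m}\big|\le E$ in each of the following two cases:
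\begin{itemize}
\item[(i)] $(j-k)(j-m)(l-k)(l-m)>0$;
\item[(ii)] $j=k$, and $j,l,m$ are distinct.
\end{itemize}
Then, with an absolute constant,
\[
\int\Big|\sum_jF_j\Big|^4\lesssim\log^2(2n)\bigg(\int\Big(\sum_j|F_j|^2\Big)^2+n^4E\bigg).
\]
\end{lemma}

Case (i) says that the pairs $\{j,l\}$ and $\{k,m\}$ are disjoint and do not cross. The other two lemmas are stated in the setting of Section \ref{S setup}, with $f$ as in \eqref{suppf}.

\begin{lemma}[Non-crossing sectors]\label{noncross}
Let $\theta_1<\dots<\theta_n$ be sectors at mutual distance at least $K\delta$. Then the functions $F_j=T_{\theta_j}f$ satisfy the hypothesis of Lemma \ref{order} with $E=\ra\|f\|_4^4$.
\end{lemma}

\begin{lemma}[Kakeya-type estimate]\label{kakeya}
$\|Sf\|_4^4\lesssim K(\log\lambda)^2\|f\|_4^4$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{SQ}]
Split the sectors into $O(K)$ families, each of which is $K\delta$-separated. Apply Lemmas \ref{noncross} and \ref{order} to each family, with $n\lesssim\lambda^{1/2}$. The triangle inequality gives
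\[
\|Tf\|_4\lesssim K(\log\lambda)^{1/2}\|Sf\|_4+\ra\|f\|_4 .
\]
Since $K=\lambda^\eps$ and $\eps$ is arbitrary, the theorem follows.
\end{proof}

Adding Lemma \ref{kakeya}, we obtain for every $\eps>0$
\begin{equation}\label{L4}
\|Tf\|_{L^4(\R^3)}\lesssim\lambda^\eps\|f\|_{L^4(\R^2)} .
\end{equation}
This is the critical case of Theorem \ref{LS}. The routine passage to the full statement is in the Appendix.

\section{Geometry of the Phase}\label{S geometry}

The next lemma is our only use of curvature.

\begin{lemma}\label{osc}
Let $\alpha,\beta,\gamma,\tilde\gamma\in J$ and $c_0,\dots,c_3\in\R$. Put
\[
\Phi=c_0\varphi(\alpha)+c_1\varphi[\alpha,\beta]+c_2\varphi[\alpha,\beta,\gamma]+c_3\varphi[\alpha,\beta,\tilde\gamma],\qquad \Lambda=\sum_{i=0}^3|c_i| .
\]
Suppose that $\Lambda>0$ and that at least one of the following holds:
\[
\textnormal{(a)}\ \ c_2c_3\ge0,\qquad \textnormal{(b)}\ \ |c_2|\le\tfrac12|c_3|,\qquad \textnormal{(c)}\ \ |c_2|+|c_3|\le|c_1| .
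\]
Then for all $\omega\in C_c^\infty(\Omega)$ and all $N$,
\[
\Big|\int e^{i\Phi(z)}\omega(z)\,dz\Big|\lesssim_N\Lambda^{-N}\|\omega\|_{C^N}.
\]
\end{lemma}

\begin{proof}
In each case $|c_0|+|c_1|+|c_2+c_3|\ge\Lambda/3$. Since the divided differences are averages, \eqref{close} gives
\[
\big|\nabla_z\Phi-c_0V_0-c_1V_1-(c_2+c_3)V_2\big|\le\kappa\Lambda/6\quad\text{on }\Omega .
\]
By \eqref{basis}, $|\nabla_z\Phi|\ge\kappa\Lambda/6$ on $\Omega$. All derivatives of $\Phi/\Lambda$ are bounded, so $N$ integrations by parts finish the proof.
\end{proof}

\section{A Sign Identity}\label{S sign}

\begin{proof}[Proof of Lemma \ref{order}]
Let $Q=\sum_j|F_j|^2$ and
\[
B=\sum_{j,k}\sgn(j-k)F_j\overline{F_k},\qquad\text{where }\sgn0=0 .
\]
Since $\overline B=-B$, we have $|B|^2=-B^2$. Expand the square and symmetrize in the two conjugated indices. This gives
\[
|B|^2=-\frac12\sum_{j,k,l,m}(e_1+e_2)\,F_j\overline{F_k}F_l\overline{F_m},
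\]
where
\[
e_1=\sgn\big((j-k)(l-m)\big),\qquad e_2=\sgn\big((j-m)(l-k)\big).
\]
We sort the terms as follows.
\begin{itemize}
\item If $e_1=-e_2$, the term vanishes. This includes every crossing quadruple.
\item If $e_1e_2=1$, we are in case (i).
\item If $e_1=0\ne e_2$, then $j\neq m$ and $l\ne k$, and at least one of $j=k$, $l=m$ holds. If exactly one holds, we are in case (ii), after swapping $(j,k)$ with $(l,m)$ if necessary. If both hold, the term is $\frac12|F_j|^2|F_l|^2$ with $j\ne l$.
\item The case $e_2=0\ne e_1$ is the same with $k$ and $m$ exchanged.
\end{itemize}
Therefore
\begin{equation}\label{Bbound}
\int|B|^2\le\int Q^2+n^4E .
\end{equation}

Replacing each $F_j$ by $e^{ijt}F_j$ changes neither $Q$ nor the hypothesis. So \eqref{Bbound} also holds, for every real $t$, for
\[
B_t=\sum_{j,k}\sgn(j-k)e^{i(j-k)t}F_j\overline{F_k}.
\]
Let $\mathcal D(t)=\sum_{|r|<n}\sgn(r)e^{-irt}$. Then
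\[
\frac1{2\pi}\int_{-\pi}^\pi\mathcal D(t)B_t\,dt=\sum_{j\ne k}F_j\overline{F_k}=\Big|\sum_jF_j\Big|^2-Q .
\]
Summing geometric series gives $|\mathcal D(t)|\lesssim\min(n,|t|^{-1})$ on $[-\pi,\pi]$, so $\|\mathcal D\|_{L^1(-\pi,\pi)}\lesssim\log(2n)$. The lemma follows from Minkowski's inequality in $L^2$.
\end{proof}

\section{Non-crossing Sectors}

\begin{proof}[Proof of Lemma \ref{noncross}]
Insert the definition of $T_\theta$ in $\int F_j\overline{F_k}F_l\overline{F_m}$ and integrate first in $z$. The four frequencies are $h_i(\alpha_i,1)$, where $h_i\approx\lambda$ and $\alpha_1,\alpha_2,\alpha_3,\alpha_4$ lie in $\theta_j,\theta_k,\theta_l,\theta_m$ respectively. The $z$-integral has an amplitude in $C_c^\infty(\Omega)$ with bounded derivatives, and its phase is
\[
\Phi=h_1\varphi(\alpha_1)-h_2\varphi(\alpha_2)+h_3\varphi(\alpha_3)-h_4\varphi(\alpha_4).
\]
Apply \eqref{newton} to each term, with $\alpha=\alpha_2$ and $\beta=\alpha_4$. This puts $\Phi$ in the form of Lemma \ref{osc}, with $\gamma=\alpha_1$, $\tilde\gamma=\alpha_3$ and
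\[
c_2=h_1(\alpha_1-\alpha_2)(\alpha_1-\alpha_4),\qquad c_3=h_3(\alpha_3-\alpha_2)(\alpha_3-\alpha_4).
\]
In both (i) and (ii) we have $l\notin\{k,m\}$. So $d_1=|\alpha_3-\alpha_2|$ and $d_2=|\alpha_3-\alpha_4|$ are at least $K\delta$, and
\[
\Lambda\ge|c_3|\approx\lambda d_1d_2\ge K^2 .
\]

In case (i), the four differences of slopes in $c_2c_3$ have the same signs as the corresponding differences of indices. Hence $c_2c_3>0$, which is (a).

In case (ii), $|\alpha_1-\alpha_2|\lesssim\delta$, and so $|\alpha_1-\alpha_4|\lesssim d_1+d_2$. Hence
\[
|c_2|\lesssim\lambda\delta(d_1+d_2)\le2K^{-1}\lambda d_1d_2\lesssim K^{-1}|c_3| ,
\]
which gives (b) for large $\lambda$.

In either case the $z$-integral is $\ra$. The four remaining integrations contribute at most $\big(\int_{|\xi|\lesssim\lambda}|\hat f|\big)^4\lesssim\lambda^8\|f\|_1^4$, and we conclude by \eqref{suppf}.
\end{proof}

The proof of Theorem \ref{SQ} is now complete.

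\section{A Kakeya-Type Estimate}\label{S kakeya}

In this section we prove Lemma \ref{kakeya}. We dominate $|T_\theta f|^2$ by a function that is constant on the fibers of $Y_\theta$, and then split that function into frequency pieces that are orthogonal by Lemma \ref{osc}.

\subsection{Decomposition}
Fix $\Psi\in C_c^\infty(\R\times(0,\infty))$ such that, for every $\theta$, the function $\Psi(A_{\theta,\delta}\xi)$ equals $1$ on the frequency support of $T_\theta$. Put
\[
f_\theta=\Psi(A_{\theta,\delta}D)f,\qquad g_\theta=w^8_{\theta,\delta}*|f_\theta|^2 .
\]
Since $T_\theta f=T_\theta f_\theta$, Lemma \ref{kernel} and the Cauchy--Schwarz inequality give $|T_\theta f|^2\lesssim g_\theta\circ Y_\theta$. Fix a nonnegative $\omega\in C_c^\infty(\Omega)$ equal to $1$ on the $z$-support of $b$. Then
\begin{equation}\label{Sg}
\|Sf\|_4^4\lesssim\int\Big|\sum_\theta g_\theta\circ Y_\theta\Big|^2\omega .
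\end{equation}
The function $\hat g_\theta$ is supported in a set $\{|A_{\theta,\delta}\xi|\le C_1\}$. In particular,
\begin{equation}\label{ghat}
\|\hat g_\theta\|_1\lesssim\delta^{-3}\|g_\theta\|_1\lesssim\delta^{-3}\|f\|_2^2 .
\end{equation}

Take $\psi\in C_c^\infty(\R^2)$ equal to $1$ on $\{|\zeta|\le C_1\}$. The function $\psi(\zeta)-\psi(2\zeta_1,4\zeta_2)$ vanishes near the origin. We can therefore write it as $\rho_1+\rho_2+\rho_3$ with $\rho_i\in C_c^\infty(\R^2)$ and, for some $c>0$,
\[
\zeta_1\ge c\ \text{ on }\supp\rho_1,\qquad \zeta_1\le-c\ \text{ on }\supp\rho_2,\qquad |\zeta_2|\ge c\ \text{ on }\supp\rho_3 .
\]
Let $s$ run over $\delta,2\delta,4\delta,\dots,s_*$, where $\frac12<s_*\le1$. Telescoping gives
\[
g_\theta=\psi(A_{\theta,s_*}D)g_\theta+\sum_{s<s_*}\sum_{i=1}^3\rho_i(A_{\theta,s}D)g_\theta .
\]
Fix one of the $O(\log\lambda)$ pairs $(\rho,s)$ that occur here, and put
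\[
G_\theta=\big(\rho(A_{\theta,s}D)g_\theta\big)\circ Y_\theta .
\]
By \eqref{Sg} and the triangle inequality, it suffices to prove
\begin{equation}\label{goal}
\int\Big|\sum_\theta G_\theta\Big|^2\omega\lesssim K\|f\|_4^4 .
\end{equation}

Partition $\R$ into intervals $\tau$ of length $s$, and keep those that meet $J$. Choose $\alpha_\tau\in\tau\cap J$; a subscript $\tau$ on $Y$, $A$, $L$ or $w$ stands for $\alpha_\tau$. Write $\theta\in\tau$ if $\alpha_\theta\in\tau$, and set $G_\tau=\sum_{\theta\in\tau}G_\theta$.

\subsection{Distant intervals}
Let $\alpha=\alpha_\theta$ and $\beta=\alpha_{\tilde\theta}$. We claim that
\begin{equation}\label{far}
\int G_\theta\overline{G_{\tilde\theta}}\,\omega=\ra\|f\|_4^4\qquad\text{if }|\alpha-\beta|\ge Ks .
\end{equation}
There are no such pairs when $s=s_*$, so we may assume that $\rho$ is one of the $\rho_i$. By Fourier inversion and \eqref{ghat}, it is enough to show that $\int e^{i\Phi}\omega=\ra$ whenever
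\[
\Phi=\xi\cdot Y_\alpha-\tilde\xi\cdot Y_\beta,\qquad A_{\alpha,s}\xi,\ A_{\beta,s}\tilde\xi\in\supp\rho .
\]
Put $\nu=\xi_1-\alpha\xi_2$ and $\tilde\nu=\tilde\xi_1-\beta\tilde\xi_2$, so that $|\nu|,|\tilde\nu|\lesssim1/s$. By \eqref{xiY},
\[
\Phi=\xi_2\varphi(\alpha)+\nu\varphi'(\alpha)-\tilde\xi_2\varphi(\beta)-\tilde\nu\varphi'(\beta).
\]
Formula \eqref{newton} and its derivative in $\gamma$ give
\begin{align*}
\varphi(\beta)&=\varphi(\alpha)-(\alpha-\beta)\varphi[\alpha,\beta],\\
\varphi'(\alpha)&=\varphi[\alpha,\beta]+(\alpha-\beta)\varphi[\alpha,\beta,\alpha],\\
\varphi'(\beta)&=\varphi[\alpha,\beta]-(\alpha-\beta)\varphi[\alpha,\beta,\beta].
\end{align*}
Thus $\Phi$ has the form in Lemma \ref{osc}, with
\[
c_1=\nu-\tilde\nu+(\alpha-\beta)\tilde\xi_2,\qquad c_2=(\alpha-\beta)\nu,\qquad c_3=(\alpha-\beta)\tilde\nu .
\]

If $\rho=\rho_1$ or $\rho_2$, then $\nu$ and $\tilde\nu$ have the same sign and $|\nu|\ge c/s$. So (a) holds and $\Lambda\ge cK$.

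If $\rho=\rho_3$, then $|\tilde\xi_2|\ge c/s^2$. For large $\lambda$ this gives $|c_1|\gtrsim K/s$, while $|c_2|+|c_3|\lesssim1/s$. So (c) holds and $\Lambda\gtrsim K$.

This proves \eqref{far}. Each $\tau$ is within distance $Ks$ of only $O(K)$ others, so the Cauchy--Schwarz inequality yields
\begin{equation}\label{orth}
\int\Big|\sum_\theta G_\theta\Big|^2\omega\lesssim K\sum_\tau\int_\Omega|G_\tau|^2+\ra\|f\|_4^4 .
\end{equation}

\subsection{A single interval}
Let $|\alpha-\beta|\le s$ and $0<r\le s$. Direct computation gives
\begin{gather*}
L_{\beta,s}L_{\alpha,r}^{-1}v=\Big(\frac{rv_1}{s},\ \frac{r^2v_2+(\beta-\alpha)rv_1}{s^2}\Big),\\
L_{\beta,s}(Y_\alpha-Y_\beta)=\Big(\frac{\varphi'(\alpha)-\varphi'(\beta)}s,\ \frac{\varphi(\alpha)+(\beta-\alpha)\varphi'(\alpha)-\varphi(\beta)}{s^2}\Big).
\end{gather*}
Consequently
\begin{equation}\label{compare}
\|L_{\beta,s}L_{\alpha,r}^{-1}\|\lesssim1,\qquad |L_{\beta,s}(Y_\alpha-Y_\beta)|\lesssim1\ \text{ on }\Omega .
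\end{equation}

Write $W=w^4_{\tau,s}$, and note that $W(y+\tilde y)\lesssim W(y)\langle L_{\tau,s}\tilde y\rangle^4$. For $\theta\in\tau$, \eqref{compare} therefore gives
\[
w^4_{\theta,s}\lesssim W,\qquad W*w^8_{\theta,\delta}\lesssim W,\qquad W(Y_\theta(z)-y)\lesssim W(Y_\tau(z)-y).
\]
The kernel of $\rho(A_{\theta,s}D)$ is $O(w^4_{\theta,s})$. Hence
\begin{equation}\label{Gtau}
|G_\tau|\lesssim\Big(W*\sum_{\theta\in\tau}|f_\theta|^2\Big)\circ Y_\tau\quad\text{on }\Omega .
\end{equation}

Let $f_\tau$ be obtained from $f$ by the Fourier multiplier
\[
\Psi_1\Big(\frac{\xi_1-\alpha_\tau\xi_2}{\lambda s},\ \frac{\xi_2}\lambda\Big).
\]
Here $\Psi_1\in C_c^\infty(\R\times(0,\infty))$ is fixed, and is chosen so that the multiplier equals $1$ on the support of $\Psi(A_{\theta,\delta}\xi)$ for all $\theta\in\tau$. We claim the pointwise inequality
\begin{equation}\label{bessel}
W*\sum_{\theta\in\tau}|f_\theta|^2\lesssim W*|f_\tau|^2 .
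\end{equation}
By translation invariance it suffices to check this at the origin. In the dual variables $v=L_{\tau,s}y$ and $\zeta=A_{\tau,s}\xi$, the measure $W\,dy$ becomes $\langle v\rangle^{-4}dv$, and $f_\theta$ is obtained from $f_\tau$ by the multiplier
\[
m_\theta(\zeta)=\Psi(A_{\theta,\delta}A_{\tau,s}^{-1}\zeta).
\]
The matrix $A_{\theta,\delta}A_{\tau,s}^{-1}$ is the transpose of $L_{\tau,s}L_{\theta,\delta}^{-1}$. So by \eqref{compare} the $m_\theta$ have bounded derivatives, and their supports have bounded overlap. By the Leibniz rule, $(h_\theta)\mapsto\sum_\theta\overline{m_\theta}h_\theta$ is bounded from $\ell^2(H^2)$ to the Sobolev space $H^2$. By duality,
\[
\sum_\theta\|m_\theta h\|_{H^{-2}}^2\lesssim\|h\|_{H^{-2}}^2 .
\]
When $h$ is the Fourier transform of $f_\tau$ in these variables, this is \eqref{bessel}.

Combining \eqref{Gtau}, \eqref{bessel}, \eqref{subm} and Young's inequality, we find
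\begin{equation}\label{one}
\int_\Omega|G_\tau|^2\lesssim\big\|W*|f_\tau|^2\big\|_2^2\lesssim\|f_\tau\|_4^4 .
\end{equation}

Finally, the multipliers defining the $f_\tau$ have boundedly overlapping supports, and their kernels are bounded in $L^1$. So $f\mapsto(f_\tau)_\tau$ is bounded from $L^p$ to $\ell^p(L^p)$ for $p=2$ and $p=\infty$. Interpolation gives
\[
\sum_\tau\|f_\tau\|_4^4\lesssim\|f\|_4^4 .
\]
With \eqref{orth} and \eqref{one}, this proves \eqref{goal}, and hence Lemma \ref{kakeya}. \qed

\section{Appendix: The Full Range of Exponents}

We deduce Theorem \ref{LS} from \eqref{L4}. By Lemma \ref{kernel}, each of the $O(\lambda^{1/2})$ operators $T_\theta$ is bounded on $L^\infty$. Interpolation with \eqref{L4} gives
\begin{equation}\label{Lp}
\|Tf\|_p\lesssim\lambda^{\frac12-\frac2p+\eps}\|f\|_p,\qquad 4\le p\le\infty .
\end{equation}

Absorb the factor $\langle\xi\rangle^{-(\mu+s_p-\sigma)}$ into the symbol in \eqref{FIO}. We must then show that $\mathcal F$ is bounded from $L^p(\R^2)$ to $L^p(\R^3)$ when $a\in S^{-r}$, where
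\[
r=s_p-\sigma>\tfrac12-\tfrac2p .
\]
Take a Littlewood--Paley partition $1=P_0(\xi)+\sum_{\lambda=2,4,\dots}P(\xi/\lambda)$. The piece of $\mathcal F$ at frequency $\lambda$ is $\lambda^{-r}T$, with
\[
b(z,\eta)=(2\pi)^{-2}\lambda^ra(z,\lambda\eta)P(\eta).
\]
These amplitudes have uniformly bounded derivatives, and they are supported in a fixed compact set on which (H1) and (H2) hold. For small $\eps$, the bounds \eqref{Lp} are therefore summable in $\lambda$.

For the piece containing $P_0$, write $e^{i\phi}=1+(e^{i\phi}-1)$. The first term gives a kernel that is Schwartz in $y$, uniformly in $z$. Where $|\xi|\approx2^{-j}$, the $k$-th derivatives in $\xi$ of the second term are $O(2^{-j}2^{jk})$, so this annulus contributes $O(2^{-3j}\langle2^{-j}y\rangle^{-4})$ to the kernel. Summing in $j$, the kernel is $O(\langle y\rangle^{-3})$. It has compact support in $z$, so this piece is bounded by H\"older's inequality. Theorem \ref{LS} follows. \qed

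\end{document}
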